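\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{convention}{Convention}[section]
\newtheorem{theoremAlphabet}{Theorem}
\renewcommand{\thetheoremAlphabet}{\Alph{theoremAlphabet}}
\numberwithin{equation}{section}

\newcommand{\teich}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\MCG}{{\rm MCG}}
\newcommand{\ext}{{\rm Ext}}
\newcommand{\id}{{\rm id}}

\begin{document}

\title[Marked length spectrum rigidity]
{Marked length spectrum rigidity for the Teichm\"uller distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when a subgroup of the mapping class group is determined by the stretch factors of its elements. We prove that it is determined as soon as its limit set is $\varepsilon$-dense in Thurston's sphere, where $\varepsilon>0$ depends only on the surface. Namely, if a homomorphism from such a subgroup to a mapping class group of no larger complexity multiplies the Teichm\"uller translation lengths by a constant, then the constant is one and the homomorphism is induced by an isometry of Teichm\"uller spaces. This applies to every infinite normal subgroup and to some convex cocompact free groups. The main step is to show that every sufficiently dense set of measured laminations, finite or infinite, is determined by its intersection numbers.
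\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Let $S$ be a connected orientable surface of finite type with negative Euler characteristic. The extended mapping class group $\MCG^*(S)$ acts isometrically on the Teichm\"uller space $(\teich(S),d_T)$. The \emph{translation length} of $\gamma\in\MCG^*(S)$ is
$$
\ell(\gamma)=\lim_{n\to\infty}\frac1n\, d_T(x,\gamma^nx).
$$
When $\gamma$ is pseudo-Anosov, $\ell(\gamma)$ is the logarithm of its stretch factor $\lambda(\gamma)$. For a subgroup $\Gamma$, the restriction of $\ell$ to $\Gamma$ is the marked length spectrum of the quotient $\teich(S)/\Gamma$. The \emph{marked length spectrum problem} asks whether this function determines the action of $\Gamma$ up to isometry.

For Zariski dense groups of isometries of symmetric spaces, the problem was solved by Kim \cite{Kim} and by Dal'Bo and Kim \cite{DK}. For Teichm\"uller space, there are three kinds of earlier results.
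\begin{enumerate}
\item
Some subgroups are algebraically rigid, so that their automorphisms are geometric with no assumption on lengths. Apart from a few surfaces, this holds for subgroups of finite index (\cite{Ivanov2}, \cite{Shackleton}). It also holds, on closed surfaces, for normal subgroups with an element of small support (\cite{BM}). It fails for general normal subgroups, since these can be free (\cite{DGO}).
\item
Wan, Xu and Yang \cite{WXY} showed that two actions with contracting elements and the same marked length spectrum have roughly isometric orbits. Kim and Zimmer \cite{KZ} proved a version of Tukia's measurable rigidity theorem \cite{Tukia} for Teichm\"uller space. Their conclusion is again a rough isometry between orbits, up to scale, whereas Tukia's conclusion is a conjugacy.
\item
Choi and Kim \cite{CK} expressed cross-ratios of intersection numbers as limits of ratios of stretch factors, and deduced that length spectra are non-arithmetic.
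\end{enumerate}
To our knowledge, it has remained open whether the marked length spectrum yields an isometry of Teichm\"uller spaces outside the algebraically rigid cases, even for normal subgroups. We answer this affirmatively for all subgroups with sufficiently dense limit set.

\subsection{Definitions}
The \emph{complexity} of the surface of genus $g$ with $p$ punctures is $\xi(S)=3g-3+p$. We call $S$ \emph{exceptional} if it is a twice-punctured torus or a closed surface of genus two.

Let $\ML(S)$ be the space of measured laminations, $i(\cdot,\cdot)$ the intersection number, and $\PML(S)$ the sphere of projective classes. A subgroup $\Gamma$ of $\MCG^*(S)$ is \emph{non-elementary} if it contains two \emph{independent} pseudo-Anosov elements, that is, two with no common fixed point in $\PML(S)$. Its \emph{limit set} $\Lambda(\Gamma)\subset\PML(S)$ is the closure of the set of fixed points of its pseudo-Anosov elements.

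\begin{convention}
We fix a metric on each sphere $\PML(S)$. A subset is \emph{$\varepsilon$-dense} if it meets every open ball of radius $\varepsilon$. Thus a subset is $\varepsilon$-dense if and only if its closure is.
\end{convention}

Let $S'$ be a second surface of positive complexity, and let $K>0$. A subset $R$ of $(\ML(S)-\{0\})\times\ML(S')$ is a \emph{$K$-correspondence} if
\begin{equation}\label{eq:correspondence}
i(F',G')=i(F,G)^K\quad\mbox{for all $(F,F'),(G,G')\in R$.}
\end{equation}
Its \emph{domain} is the set $\{[F]\mid (F,F')\in R\}\subset\PML(S)$.

\subsection{Results}

\begin{theoremAlphabet}[Marked length spectrum rigidity]\label{thm:A}
Suppose $\xi(S)\ge2$. There is $\varepsilon=\varepsilon(S)>0$ with the following property. Let $\Gamma$ be a non-elementary subgroup of $\MCG^*(S)$ whose limit set is $\varepsilon$-dense. Let $\xi(S')\le\xi(S)$ and $K>0$, and let $\rho\colon\Gamma\to\MCG^*(S')$ be a homomorphism such that
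\begin{equation}\label{eq:spectrum}
\ell(\rho(\gamma))=K\,\ell(\gamma)
\end{equation}
for every pseudo-Anosov $\gamma\in\Gamma$. Then $K=1$, and there is a unique surjective isometry $\Phi\colon\teich(S)\to\teich(S')$ with
$$
\Phi\circ\gamma=\rho(\gamma)\circ\Phi\quad(\gamma\in\Gamma).
$$
If neither $S$ nor $S'$ is exceptional, $\rho$ is the conjugation by a homeomorphism $S\to S'$.
\end{theoremAlphabet}

We do not assume that $\Gamma$ is finitely generated, that $\rho$ is injective, or that $\rho$ takes pseudo-Anosov elements to pseudo-Anosov elements. We deduce Theorem \ref{thm:A} from the following statement, in which no group appears.

\begin{theoremAlphabet}[Rigidity of dense configurations]\label{thm:B}
Suppose that $\xi(S)\ge2$ and that $S$ is not exceptional. There is $\varepsilon=\varepsilon(S)>0$ with the following property. Let $S'$ be a non-exceptional surface with $\xi(S')\le\xi(S)$, let $K>0$, and let $R$ be a $K$-correspondence whose domain is $\varepsilon$-dense. Then $K=1$, and there is a homeomorphism $h\colon S\to S'$, unique up to isotopy, such that $F'=h(F)$ for all $(F,F')\in R$.
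\end{theoremAlphabet}

When $K=1$ and $R$ is the graph of a self-homeomorphism of $\ML(S)$, this is a theorem of Ohshika and Papadopoulos \cite{OP} (see also \cite{Luo2}). In Theorem \ref{thm:B} the set $R$ may be finite. Aramayona and Leininger \cite{AL} constructed particular finite sets of curves that are determined by their pattern of disjointness. Here \emph{every} $\varepsilon$-dense set is rigid, even if no two of its members are disjoint.

\subsubsection*{Subgroups with full limit set}

\begin{corollary}[Full limit sets]\label{coro:full}
For $j=1,2$, let $\xi(S_j)\ge2$, and let $\Gamma_j$ be a non-elementary subgroup of $\MCG^*(S_j)$ with $\Lambda(\Gamma_j)=\PML(S_j)$. Any isomorphism $\Gamma_1\to\Gamma_2$ that multiplies $\ell$ by a positive constant is induced by an isometry $\teich(S_1)\to\teich(S_2)$.
\end{corollary}

\begin{corollary}[Normal subgroups]\label{coro:normal}
Suppose that $\xi(S)\ge2$ and that $S$ is not exceptional. For every infinite normal subgroup $N$ of $\MCG^*(S)$, conjugation gives an isomorphism
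$$
\MCG^*(S)\to\{\rho\in{\rm Aut}(N)\mid \ell\circ\rho=\ell\}.
$$
\end{corollary}

\subsubsection*{Finitely generated subgroups}
Since $\varepsilon$ does not depend on $\Gamma$, Theorem \ref{thm:A} also applies to groups whose limit sets are Cantor sets.

\begin{corollary}[Rigid Schottky groups]\label{coro:schottky}
Suppose $\xi(S)\ge2$. There are pseudo-Anosov classes $\varphi_1,\dots,\varphi_m$ such that the conclusion of Theorem \ref{thm:A} holds for every subgroup containing a non-zero power of each $\varphi_j$. In particular, it holds for some convex cocompact free groups.
\end{corollary}

\subsubsection*{Measurable rigidity}
For groups with $\varepsilon$-dense limit set, we can replace the rough isometry in the theorem of Kim and Zimmer by a conjugacy. We use the terminology of \cite{KZ}.

\begin{corollary}[Tukia's theorem for Teichm\"uller space]\label{coro:tukia}
Let $S_1$ and $S_2$ be closed surfaces with ${\rm genus}(S_1)\ge{\rm genus}(S_2)\ge2$. For $j=1,2$, let $\Gamma_j$ be a non-elementary group of orientation preserving mapping classes of $S_j$, and let $\mu_j$ be a Busemann Patterson--Sullivan measure for $\Gamma_j$ of dimension $\delta_j>0$ on the Gardiner--Masur boundary. Suppose that
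\begin{enumerate}
\item
$\Lambda(\Gamma_1)$ is $\varepsilon(S_1)$-dense and $\sum_{\gamma\in\Gamma_1}e^{-\delta_1d_T(x,\gamma x)}=\infty$;
\item
there are an epimorphism $\rho\colon\Gamma_1\to\Gamma_2$ and a measurable, injective, $\rho$-equivariant boundary map $f$, defined $\mu_1$-almost everywhere, such that $f_*\mu_1$ and $\mu_2$ are not mutually singular.
\end{enumerate}
Then $\delta_1=\delta_2$, and $\rho$ is induced by an isometry $\teich(S_1)\to\teich(S_2)$.
\end{corollary}

Neither the assumption on the limit set nor the assumption on the complexity can be removed from Theorem \ref{thm:A} (see \S\ref{subsec:examples}). We do not classify the isospectral pairs that occur without them. The constant $\varepsilon$ comes from a compactness argument and is not explicit.

\subsection{Plan of this paper}
In \S\ref{sec:theory} we collect standard facts. In \S\ref{sec:dual} we recognize simple closed curves by finitely many vanishing conditions. In \S\ref{sec:limits} we describe how a configuration of laminations with bounded intersection numbers can degenerate. In \S\ref{sec:local} we show that the intersection number, which is bilinear near almost every pair, has no infinitesimal linear symmetry.

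We prove Theorem \ref{thm:B} in \S\ref{sec:B}. There, \S\ref{sec:dual} and \S\ref{sec:limits} show that a correspondence with a very dense domain is close to a homeomorphism, and \S\ref{sec:local} shows that it then agrees with the homeomorphism. Theorem \ref{thm:A} and the corollaries are proved in \S\ref{sec:A}. The Appendix contains the proof of two estimates on twisting.

\section{Teichm\"uller theory}\label{sec:theory}
General references for this section are \cite{FLP}, \cite{Ivanov} and \cite{PH}.

\subsection{Measured laminations}\label{subsec:laminations}
A \emph{curve} is the isotopy class of a non-trivial, non-peripheral simple closed curve. We identify measured laminations with measured foliations. The weighted curves are dense in $\ML(S)$. The intersection number is continuous and satisfies $i(F,F)=0$, and each $F\in\ML(S)$ is determined by its intersection numbers with curves.

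We have $i(F,G)>0$ exactly when the supports of $F$ and $G$ cross. The support of $F$ is a finite disjoint union of minimal components. Each of them is a curve or fills a subsurface of positive complexity. These subsurfaces have disjoint interiors, and no closed component lies in the interior of one of them. If $L$ fills a subsurface $Y$, any measured lamination that crosses $\partial Y$ also crosses $L$.

\begin{convention}
The letter $\Sigma$ denotes a finite, possibly empty, disjoint union of surfaces of positive complexity. The space $\ML(\Sigma)$ is the product of the spaces of its components. The complexity and the intersection number are the sums over the components.
\end{convention}

\begin{lemma}[Criterion for convergence]\label{lem:convergence}
Let $F,F_n\in\ML(S)$. Suppose that for every curve $\alpha$ there is a sequence $\alpha_n\to\alpha$ in $\ML(S)$ with $i(F_n,\alpha_n)\to i(F,\alpha)$. Then $F_n\to F$.
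\end{lemma}

\begin{proof}
If $\{F_n\}$ were unbounded, a subsequence of $t_nF_n$ with $t_n\to0$ would converge to a non-zero lamination that has intersection number zero with every curve. This is impossible. Hence $\{F_n\}$ is bounded, and every accumulation point has the same intersection numbers with curves as $F$.
\end{proof}

\subsection{Coordinates}\label{subsec:coordinates}
By a \emph{chart} we mean a train-track chart. It identifies an open cone of $\ML(S)$ with an open cone in a vector space of dimension $2\xi(S)$. There are countably many charts, they are permuted by $\MCG^*(S)$, and the transition maps are piecewise linear. The words ``almost every'' refer to the Lebesgue measure in charts. The intersection number is locally Lipschitz in charts (\cite{Rees}, \cite{LS}).

For a pants decomposition $P$, the \emph{Dehn--Thurston coordinates} form a homogeneous homeomorphism
$$
\ML(S)\to(\mathbb{R}^2/\pm1)^P,\qquad
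F\mapsto\bigl(v_\gamma(F)\bigr)_{\gamma\in P},\quad
v_\gamma(F)=\pm(m_\gamma(F),t_\gamma(F)).
$$
Here $m_\gamma(F)=i(F,\gamma)$, and $t_\gamma(F)$ is the twisting number. When $m_\gamma(F)=0$, $|t_\gamma(F)|$ is the weight of $\gamma$ in $F$. The Dehn twist $T_\gamma$ adds $m_\gamma$ to $t_\gamma$ and changes no other coordinate. For the once-punctured torus, the intersection number is the absolute value of the determinant on $\mathbb{R}^2/\pm1$.

We set
$$
\Delta_\gamma(F,G)=|\det(v_\gamma(F),v_\gamma(G))|.
$$
Let $F^\gamma$ be the lamination obtained from $F$ by replacing $t_\gamma(F)$ with $0$. The following lemma is proved in the Appendix.

\begin{lemma}[Twisting estimates]\label{lem:twist}
There is $C>0$, depending only on the coordinates, such that for all $\gamma\in P$ and $F,G\in\ML(S)$,
\begin{align}
\Delta_\gamma(F,G)&\le i(F,G)+C\,m_\gamma(F)m_\gamma(G),\label{eq:twist1}\\
|i(F,G)-i(F^\gamma,G^\gamma)|&\le\Delta_\gamma(F,G)+C\,m_\gamma(F)m_\gamma(G).\label{eq:twist2}
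\end{align}
\end{lemma}

\subsection{Extremal length}\label{subsec:extremal}
The extremal length $\ext_x(F)$ is continuous on $\teich(S)\times\ML(S)$. If $x$ contains an embedded annulus of modulus $M$ with core $\alpha$, then $\ext_x(w\alpha)\le w^2/M$. The points at which two filling curves have bounded extremal lengths form a relatively compact subset of $\teich(S)$.

By Bers' theorem on pants decompositions and the collar lemma (\cite{Buser}), there is $B=B(S)$ such that every $x\in\teich(S)$ has a pants decomposition whose curves have extremal length at most $B$. We also use Minsky's inequality \cite{Minsky1}:
\begin{equation}\label{eq:minsky}
i(F,G)^2\le\ext_x(F)\,\ext_x(G).
\end{equation}

\subsection{Mapping classes}\label{subsec:mapping}
A pseudo-Anosov class $\varphi$ has laminations $\varphi^\pm\in\ML(S)$ with $\varphi(\varphi^\pm)=\lambda(\varphi)^{\pm1}\varphi^\pm$. We normalize them by $i(\varphi^+,\varphi^-)=1$. We have $i(F,\varphi^\pm)>0$ unless $F$ is a multiple of $\varphi^\pm$, and
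\begin{equation}\label{eq:northsouth}
\lambda(\varphi)^{-n}\varphi^n(F)\to i(F,\varphi^-)\,\varphi^+
\end{equation}
locally uniformly on $\{F\mid i(F,\varphi^-)>0\}$ (see Lemma 2.2 of \cite{CK}). A mapping class fixes $[\varphi^+]$ if and only if it fixes $[\varphi^-]$, if and only if it commutes with a positive power of $\varphi$.

A non-elementary group acts minimally on its limit set (\cite{MP}), and passing to a subgroup of finite index does not change the limit set. The limit set of $\MCG^*(S)$ is $\PML(S)$.

We use Ivanov's decomposition of subgroups (Chapter 7 of \cite{Ivanov}). Let $H$ be a group of orientation preserving mapping classes that act trivially on $H_1(S;\mathbb{Z}/3\mathbb{Z})$. There is a possibly empty multicurve $\sigma$ such that $H$ preserves every component $Y$ of $S-\sigma$, and the group induced on each $Y$ is trivial or contains a pseudo-Anosov class. For $f\in H$ we have
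\begin{equation}\label{eq:max}
\ell(f)=\max_Y\ell(f|_Y),
\end{equation}
where pairs of pants contribute $0$. Indeed, both sides equal the logarithm of the largest stretch factor of a pseudo-Anosov piece of $f$, or $0$ if there is none (\cite{Bers}).

Finally, let $S$ be exceptional. Its quotient by the hyperelliptic involution is a sphere $\overline S$ with five or six punctures. The quotient map induces an isometry $\teich(S)\to\teich(\overline S)$ and a homeomorphism $\PML(S)\to\PML(\overline S)$. Both are equivariant under a homomorphism $\MCG^*(S)\to\MCG^*(\overline S)$ which takes pseudo-Anosov classes to pseudo-Anosov classes (see \cite{EK} and \cite{Luo1}). If $S$ is not exceptional and $\xi(S)\ge2$, then $\MCG^*(S)$ acts faithfully on the set of curves and is the isometry group of $\teich(S)$ (\cite{Royden}, \cite{EK}).

\section{Dual systems}\label{sec:dual}

\subsection{Recognition of curves}
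A \emph{dual system of length $m$} on $\Sigma$ consists of $F_1,\dots,F_m,G_1,\dots,G_m\in\ML(\Sigma)$ such that
$$
i(F_j,F_k)=0\ \mbox{ for all $j,k$},\qquad
i(F_j,G_k)>0\ \mbox{ if and only if $j=k$}.
$$
For instance, a pants decomposition together with dual curves is a dual system of length $\xi(\Sigma)$. Hence every curve is the first member of such a system.

A dual system certifies that the null sets of $F_1$, $F_1+F_2$, $\dots$ decrease strictly. The technique of recognizing curves by the longest chains of this kind is due to Papadopoulos \cite{Papadopoulos} and Ohshika \cite{Ohshika}, and appears in terms of null sets in \S9.1 of Miyachi \cite{Miyachi}. We need a version that involves only finitely many laminations.

\begin{lemma}[Length of dual systems]\label{lem:dual}
A dual system on $\Sigma$ has length $m\le\xi(\Sigma)$. If $m=\xi(\Sigma)$, each $F_j$ is supported in one component of $\Sigma$. If in addition that component has complexity at least two, $F_j$ is a weighted curve.
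\end{lemma}

\begin{proof}
The union $L$ of the supports of the $F_j$ is the support of a measured lamination. Let $Q$ consist of the closed components of $L$, together with one non-peripheral curve in the subsurface filled by each other minimal component. Then $Q$ is a multicurve, so $L$ has at most $\xi(\Sigma)$ minimal components.

Choose a minimal component $L_j$ of $F_j$ that is crossed by $G_j$. For $k\ne j$, the lamination $G_j$ does not cross $F_k$, so $L_j$ is not a component of $F_k$. Hence $L_1,\dots,L_m$ are distinct, and $m\le\xi(\Sigma)$.

Suppose $m=\xi(\Sigma)$. Then $L_1,\dots,L_m$ are all the minimal components of $L$, the support of $F_j$ is $L_j$, and $Q$ is a pants decomposition. Suppose that $L_j$ is not closed, and let $Y$ be the subsurface it fills. Exactly one curve of $Q$ is non-peripheral in $Y$, so $\xi(Y)=1$.

If $Y$ is not a component of $\Sigma$, some component $c$ of $\partial Y$ is a curve of $\Sigma$. It is disjoint from $Q$ and hence belongs to $Q$. It is not one of the curves chosen inside the filled subsurfaces, so $c=L_k$ for some $k\ne j$. Then $G_k$ crosses $\partial Y$ and therefore crosses $L_j$. This contradicts $i(F_j,G_k)=0$. Thus a non-closed $L_j$ lies in a component of complexity one.
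\end{proof}

\subsection{Almost equilateral sequences}

\begin{lemma}\label{lem:equilateral}
Let $C\ge1$. There is no infinite sequence $\{H_j\}$ in $\ML(\Sigma)$ with $1\le i(H_j,H_k)\le C$ for all $j\ne k$.
\end{lemma}

\begin{proof}
We use induction on $\xi(\Sigma)$. The case of the empty surface is trivial. Such a sequence has no convergent subsequence, because $i$ is continuous and vanishes on the diagonal. Hence there are $t_j\to0$ such that a subsequence of $t_jH_j$ converges to some $H\ne0$. We have $i(H,H_k)=0$ for every $k$.

Let $L$ be a minimal component of $H$. Let $Y$ be the subsurface filled by $L$, or an annular neighborhood of $L$ if it is closed. No $H_k$ crosses $L$ or $\partial Y$. Delete from each $H_k$ the components that equal $L$ or are parallel to $\partial Y$. This does not change the numbers $i(H_j,H_k)$, and the resulting laminations lie in $\Sigma-Y$. This surface has smaller complexity, which contradicts the induction hypothesis.
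\end{proof}

\section{Limits of configurations}\label{sec:limits}
In this section, $S$ is any connected surface of positive complexity.

\subsection{Pants decompositions adapted to a configuration}
The proof of the next lemma uses Thurston's flat surface made of rectangles \cite{Thurston}. A similar use of a dual square complex is made in \cite{AGPS}.

\begin{lemma}[Adapted pants decomposition]\label{lem:pants}
For any $F_1,\dots,F_r\in\ML(S)$, there is a pants decomposition $P$ such that
$$
i(F_j,\gamma)^2\le B\Bigl(1+\sum_{k=1}^ri(F_j,F_k)\Bigr)
\quad(\gamma\in P,\ 1\le j\le r).
$$
\end{lemma}

\begin{proof}
Let $F_{r+1}$ and $F_{r+2}$ be two filling curves, with positive weights so small that $i(F_j,F_{r+1})+i(F_j,F_{r+2})\le1$ for $j\le r$. By \S\ref{subsec:extremal}, it suffices to find $x\in\teich(S)$ with
\begin{equation}\label{eq:adapted}
\ext_x(F_j)\le\sum_{k=1}^{r+2}i(F_j,F_k)\quad(1\le j\le r+2).
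\end{equation}

Suppose first that $F_j=w_jc_j$ for distinct curves $c_j$ and weights $w_j>0$. Put the curves pairwise in minimal position, without triple points. Their union is connected, and its complementary regions are disks and once-punctured disks. The dual cell decomposition has one quadrilateral at each crossing, and we place the punctures at its vertices. Make the quadrilateral at a crossing of $c_j$ and $c_k$ into a Euclidean rectangle, in which the sides crossed by $c_j$ have length $w_j$ and those crossed by $c_k$ have length $w_k$. This defines a point $x\in\teich(S)$.

The rectangles along $c_j$ form a flat annulus with embedded interior. Its height is $w_j$ and its circumference is $\sum_kw_k\,i(c_j,c_k)$. Therefore
$$
\ext_x(F_j)\le w_j\sum_kw_k\,i(c_j,c_k),
$$
which is \eqref{eq:adapted}.

In general, approximate $F_1,\dots,F_r$ by such weighted curves, keeping $F_{r+1}$ and $F_{r+2}$ fixed. By \eqref{eq:adapted} for $j=r+1,r+2$, the corresponding points stay in a compact subset of $\teich(S)$. Any accumulation point satisfies \eqref{eq:adapted}.
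\end{proof}

\subsection{Compactness}
A configuration may degenerate along a multicurve. As in Minsky's product region theorem \cite{Minsky2}, each curve of the multicurve then behaves like a separate surface of complexity one.

\begin{proposition}[Compactness of configurations]\label{prop:compact}
Let $J$ be a countable set, and let $F_{n,j}\in\ML(S)$ for $n\in\mathbb{N}$ and $j\in J$. Suppose that the limits
$$
I_{jk}=\lim_{n\to\infty}i(F_{n,j},F_{n,k})
$$
exist and are finite. Then there are a surface $\Sigma$ with $\xi(\Sigma)=\xi(S)$ and laminations $H_j\in\ML(\Sigma)$ such that
\begin{equation}\label{eq:comparable}
I_{jk}\le i(H_j,H_k)\le(2\xi(S)+1)I_{jk}\quad(j,k\in J),
\end{equation}
and one of the following holds.
\begin{itemize}
\item[{\rm (a)}]
$\Sigma=S$, and there are mapping classes $g_n$ such that, along a subsequence, $g_n(F_{n,j})\to H_j$ for every $j$.
\item[{\rm (b)}]
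Some component of $\Sigma$ is a once-punctured torus.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $J=\mathbb{N}$. We pass to subsequences freely by the diagonal argument. For each $n$, we may also apply one mapping class to all the $F_{n,j}$.

Set $M_{jk}=\sup_ni(F_{n,j},F_{n,k})$ and $a_k=2^{-k}/(1+\max_{j\le k}M_{jk})$. Then $\sum_ka_kM_{jk}<\infty$ for every $j$. Applying Lemma \ref{lem:pants} to $a_1F_{n,1},\dots,a_nF_{n,n}$, we obtain pants decompositions $P_n$ such that $i(F_{n,j},P_n)$ is bounded in $n$ for each $j$. There are finitely many pants decompositions up to homeomorphism. So we may assume that $P_n=P$ for all $n$, and that $m_\gamma(F_{n,j})$ converges for all $\gamma\in P$ and all $j$. By \eqref{eq:twist1}, the numbers $\Delta_\gamma(F_{n,j},F_{n,k})$ are bounded in $n$. We may assume that they converge to limits $\Delta^\gamma_{jk}$. Define
$$
P_0=\{\gamma\in P\mid m_\gamma(F_{n,j})\to0\mbox{ for every $j$}\}.
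$$

Let $\gamma\in P-P_0$, and choose $k$ with $\lim_nm_\gamma(F_{n,k})>0$. After applying powers of $T_\gamma$, we may assume that $t_\gamma(F_{n,k})$ is bounded. Since $\Delta_\gamma(F_{n,j},F_{n,k})$ is bounded, so is $t_\gamma(F_{n,j})$ for each $j$. Thus we may assume that $v_\gamma(F_{n,j})$ converges for all $\gamma\in P-P_0$ and all $j$. If $P_0$ is empty, we obtain (a), and $i(H_j,H_k)=I_{jk}$.

Suppose $P_0\ne\emptyset$. Let $F^\circ_{n,j}$ be obtained from $F_{n,j}$ by replacing $t_\gamma$ with $0$ for all $\gamma\in P_0$. It converges to a lamination $H^\circ_j$ with $v_\gamma(H^\circ_j)=0$ for $\gamma\in P_0$. This means that $H_j^\circ$ is a measured lamination on $S-P_0$. Apply \eqref{eq:twist1} to each $\gamma\in P_0$, and apply \eqref{eq:twist2} successively to the curves of $P_0$. The error terms tend to zero, and we obtain
\begin{equation}\label{eq:limit-estimates}
\Delta^\gamma_{jk}\le I_{jk}\quad(\gamma\in P_0),\qquad
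|I_{jk}-i(H_j^\circ,H_k^\circ)|\le\sum_{\gamma\in P_0}\Delta^\gamma_{jk}.
\end{equation}

We claim that for each $\gamma\in P_0$ there are vectors $w^\gamma_j\in\mathbb{R}^2$ with $|\det(w^\gamma_j,w^\gamma_k)|=\Delta^\gamma_{jk}$. If all the $\Delta^\gamma_{jk}$ vanish, take $w_j^\gamma=0$. Otherwise let $\Delta^\gamma_{pq}>0$. For large $n$, there is a matrix $A_n$ of determinant $\pm1$ that sends $v_\gamma(F_{n,p})$ to $(1,0)$ and $v_\gamma(F_{n,q})$ to $(0,\Delta_\gamma(F_{n,p},F_{n,q}))$. For each $j$, the vector $A_nv_\gamma(F_{n,j})$ has bounded determinants with these two vectors, so it is bounded. Its limit along a subsequence is the desired $w^\gamma_j$.

Let $\Sigma$ consist of the components of $S-P_0$ of positive complexity, together with one once-punctured torus for each $\gamma\in P_0$. Then $\xi(\Sigma)=\xi(S)$. Set $H_j=(H_j^\circ,(\pm w^\gamma_j)_{\gamma\in P_0})\in\ML(\Sigma)$. We have
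$$
i(H_j,H_k)=i(H_j^\circ,H_k^\circ)+\sum_{\gamma\in P_0}\Delta^\gamma_{jk},
$$
and \eqref{eq:comparable} follows from \eqref{eq:limit-estimates}.
\end{proof}

\section{Local structure of the intersection number}\label{sec:local}
In this section, we assume $\xi(S)\ge2$.

\subsection{Boxes}
A \emph{box} is a pair $(V,V^*)$ of non-empty open cones in $\ML(S)-\{0\}$, each contained in a chart, such that in these charts $i$ coincides on $V\times V^*$ with a non-degenerate bilinear form. This form is positive on $V\times V^*$, because a non-zero linear function has no minimum on an open set. If $(V,V^*)$ is a box, so are $(V^*,V)$ and $(gV,gV^*)$ for $g\in\MCG^*(S)$. The following lemma is a standard consequence of period coordinates.

\begin{lemma}[Existence of boxes]\label{lem:boxes}
For almost every pair $(F,G)$, and any charts containing $F$ and $G$ respectively, there is a box $(V,V^*)$ in these charts with $F\in V$ and $G\in V^*$.
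\end{lemma}

\begin{proof}
At almost every point, each transition map defined there is linear in a neighborhood. Hence it suffices to find a box in some pair of charts.

Almost every pair $(F,G)$ consists of the vertical and horizontal foliations of a quadratic differential $q$ that has simple zeros, a simple pole at each puncture, and no vertical or horizontal saddle connection (\cite{Masur}, \cite{GM}). Let $E$ be the anti-invariant part of the first real cohomology group of the orienting double cover of $q$. It has dimension $2\xi(S)$, and the cup product is non-degenerate on it. The classes $u,v\in E$ of the real and imaginary parts of $\sqrt q$ are local coordinates on the space of marked quadratic differentials.

Triangulate $q$ by saddle connections. The triangulation persists near $q$, and no edge becomes vertical or horizontal. The vertical and horizontal foliations are carried by train tracks dual to the triangulation, with weights equal to the absolute values of the real and imaginary parts of the periods of the edges. Thus $u$ and $v$ are linear coordinates in charts around $F$ and $G$ respectively. The intersection number of the two foliations is the area of the differential, which is a non-zero constant multiple of the cup product of $u$ and $v$.
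\end{proof}

\subsection{Linear symmetries}

\begin{proposition}[Discreteness of linear symmetries]\label{prop:discrete}
Let $V$ be a non-empty open cone in a chart, and let $W$ be the vector space of the chart. There are finitely many boxes $(V_s,V_s^*)$ in this chart, with $V_s,V_s^*\subset V$, whose bilinear forms $b_s$ have the following property: the group
$$
\mathsf{G}=\{L\in{\rm GL}(W)\mid b_s(Lu,Lv)=b_s(u,v)\mbox{ for all $s$ and all $u,v\in W$}\}
$$
is discrete.
\end{proposition}

\begin{proof}
Consider all boxes in this chart whose two cones lie in $V$. Their forms span a finite dimensional space of bilinear forms on $W$. Choose finitely many boxes whose forms $b_s$ span it. Then $\mathsf{G}$ is a closed subgroup of ${\rm GL}(W)$ that preserves the form of every such box. We show that any element $X$ of its Lie algebra is zero.

By Lemma \ref{lem:boxes}, the derivative of $i$ along the vector field $(XF,XG)$ vanishes at almost every $(F,G)\in V\times V$. Since $i$ is locally Lipschitz, Fubini's theorem shows that $i$ is constant along almost every flow line in $V\times V$. By continuity it is constant along all of them. Hence, for any $F,G\in V$,
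\begin{equation}\label{eq:flow}
i(e^{tX}F,e^{tX}G)=i(F,G)
\end{equation}
for all sufficiently small $|t|$.

Let $\varphi$ be a pseudo-Anosov class with $\varphi^+\in V$. Fix a dual system of length $\xi(S)$ that consists of curves, and let $\alpha$ be its first member. For large $n$, the image of the system under $\varphi^n$ lies in $V$. By \eqref{eq:flow}, the map $e^{tX}$ takes this image to a dual system when $|t|$ is small. By Lemma \ref{lem:dual}, $e^{tX}\varphi^n(\alpha)$ is a weighted curve for all small $|t|$. There are only countably many curves, so its projective class is independent of $t$. Thus $\varphi^n(\alpha)$ is an eigenvector of $X$.

Letting $n\to\infty$, we see that $\varphi^+$ is an eigenvector of $X$. The multiples of such laminations $\varphi^+$ are dense in $V$. Hence every vector of the open set $V$ is an eigenvector, and $X=c\cdot\id$ for some $c\in\mathbb{R}$. Since $e^{tX}$ preserves a non-zero bilinear form, $c=0$.
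\end{proof}

\section{Rigidity of correspondences}\label{sec:B}
In this section, we prove Theorem \ref{thm:B}. Let $S$ and $S'$ be non-exceptional surfaces with $\xi(S')\le\xi(S)$ and $\xi(S)\ge2$. For each $n$, let $R_n$ be a $K_n$-correspondence whose domain is $\varepsilon_n$-dense, where $\varepsilon_n\to0$. We shall show that, along a subsequence, $K_n=1$ and $R_n$ is contained in the graph of a map induced by a homeomorphism.

Adding the pairs $(tF,t^{K_n}F')$ for $t>0$ and $(F,F')\in R_n$ preserves \eqref{eq:correspondence}. We therefore assume that $R_n$ contains these pairs. Then every non-zero $F\in\ML(S)$ admits a sequence $(F_n,F'_n)\in R_n$ with $F_n\to F$. We call it a \emph{sequence over $F$}.

\subsection{Bounds for the exponents}

\begin{lemma}\label{lem:exponents}
The sequence $\{K_n\}$ is bounded away from $0$ and $\infty$.
\end{lemma}

\begin{proof}
Suppose that $K_n\to0$ along a subsequence. Take infinitely many pairwise intersecting curves $\alpha_j$, and sequences $(F_{n,j},F'_{n,j})$ over them. Then $i(F'_{n,j},F'_{n,k})\to1$ for $j\ne k$. Proposition \ref{prop:compact}, applied on $S'$, gives laminations $H_j$ with $1\le i(H_j,H_k)\le2\xi(S')+1$ for $j\neq k$. This contradicts Lemma \ref{lem:equilateral}.

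Suppose next that $K_n\to\infty$ along a subsequence. The directional foliations $E_\theta$ of a quadratic differential of area one on $S$ satisfy $i(E_\theta,E_{\theta'})=|\sin(\theta-\theta')|$. Let $m=\xi(S)+1$ and $0<\theta_1<\dots<\theta_m<\pi/2$. Set $F_j=E_{\theta_j}$ and $G_j=E_{\theta_j+\pi/2}$. Then $i(F_j,G_j)=1$, and all other intersection numbers among these $2m$ laminations are less than one.

Take sequences over the $F_j$ and the $G_j$. Rescaling by factors that tend to one, we may assume $i(F_{n,j},G_{n,j})=1$ for large $n$. Then $i(F'_{n,j},G'_{n,j})=1$, and all other intersection numbers among the $F'_{n,j}$ and $G'_{n,k}$ tend to zero. By Proposition \ref{prop:compact}, there is a dual system of length $m$ on a surface of complexity $\xi(S')<m$. This contradicts Lemma \ref{lem:dual}.
\end{proof}

\subsection{Convergence to a homeomorphism}
We use the following case of Theorem 1 of Shackleton \cite{Shackleton}, which extends the theorems of Ivanov, Korkmaz and Luo on automorphisms of the complex of curves.

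\begin{theorem}[Shackleton]\label{thm:shackleton}
Let $S$ and $S'$ be non-exceptional surfaces with $\xi(S)=\xi(S')\ge2$. Any injective simplicial map from the complex of curves of $S$ to that of $S'$ is induced by a homeomorphism.
\end{theorem}

\begin{proposition}[Convergence]\label{prop:convergence}
After passing to a subsequence and identifying $S'$ with $S$ by homeomorphisms depending on $n$, we have $K_n\to1$ and the following property.
\begin{itemize}
\item[$(*)$]
If $(F_n,F'_n)\in R_n$ and $F_n\to F$ along some subsequence, then $F'_n\to F$ along the same subsequence.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:exponents}, we may assume $K_n\to K\in(0,\infty)$. For every curve $\alpha$ on $S$, fix a sequence $(\alpha_n,\alpha'_n)$ over $\alpha$. Then $i(\alpha'_n,\beta'_n)\to i(\alpha,\beta)^K$ for all curves $\alpha$ and $\beta$. Proposition \ref{prop:compact} gives a surface $\Sigma$ with $\xi(\Sigma)=\xi(S')$ and laminations $H_\alpha\in\ML(\Sigma)$ such that
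\begin{equation}\label{eq:pattern}
i(H_\alpha,H_\beta)=0\quad\mbox{if and only if}\quad i(\alpha,\beta)=0.
\end{equation}

Every curve is the first member of a dual system of curves of length $\xi(S)$. By \eqref{eq:pattern} and Lemma \ref{lem:dual}, $\xi(\Sigma)=\xi(S)$, and each $H_\alpha$ lies in one component of $\Sigma$. Intersecting curves give the same component, and any two curves are both crossed by a third. Hence all the $H_\alpha$ lie in a single component. This component carries a dual system of length $\xi(S)=\xi(\Sigma)$, so it is the whole of $\Sigma$. As $\xi(S)\ge2$, case (b) of Proposition \ref{prop:compact} is excluded.

We are thus in case (a). After applying mapping classes of $S'$, we have $\alpha'_n\to H_\alpha$ and
\begin{equation}\label{eq:limit-K}
i(H_\alpha,H_\beta)=i(\alpha,\beta)^K.
\end{equation}
By Lemma \ref{lem:dual}, $H_\alpha=w_\alpha\,c(\alpha)$ for a curve $c(\alpha)$ on $S'$ and a weight $w_\alpha>0$. Given two distinct curves, there is a curve that has intersection number zero with exactly one of them. So \eqref{eq:pattern} shows that $c$ is an injective simplicial map. By Theorem \ref{thm:shackleton}, we may identify $S'$ with $S$ so that $c$ is the identity. Then \eqref{eq:limit-K} becomes
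$$
w_\alpha w_\beta=i(\alpha,\beta)^{K-1}\quad\mbox{whenever $i(\alpha,\beta)>0$.}
$$

Let $\beta$ be any curve. Choose $\alpha$ crossing $\beta$, and put $\beta^{(k)}=T_\alpha^k(\beta)$ for $k\ge1$. Since $i(\alpha,\beta^{(k)})=i(\alpha,\beta)$, we have $w_{\beta^{(k)}}=w_\beta$. Since $i(\beta,\beta^{(k)})=k\,i(\alpha,\beta)^2$, we get
$$
w_\beta^2=\bigl(k\,i(\alpha,\beta)^2\bigr)^{K-1}\quad\mbox{for all $k\ge1$.}
$$
Hence $K=1$ and $w_\beta=1$. We have shown that $\alpha'_n\to\alpha$ for every curve $\alpha$.

In the situation of $(*)$, we have $i(F'_n,\alpha'_n)=i(F_n,\alpha_n)^{K_n}\to i(F,\alpha)$. Therefore $F'_n\to F$ by Lemma \ref{lem:convergence}.
\end{proof}

From now on we assume the conclusion of Proposition \ref{prop:convergence}, and we put $d=2\xi(S)$.

\subsection{The exponents are eventually one}

\begin{lemma}\label{lem:K=1}
$K_n=1$ for all large $n$.
\end{lemma}

\begin{proof}
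Fix a box $(V,V^*)$ with bilinear form $b$. For $F_0,\dots,F_d\in V$ and $G_0,\dots,G_d\in V^*$, put $M_{jk}=b(F_j,G_k)>0$ and
$$
D(\kappa)=\det\bigl(M_{jk}^{\,\kappa}\bigr)_{0\le j,k\le d}.
$$
The matrix $M=(M_{jk})$ has rank at most $d$, so $D(1)=0$ for every choice of the laminations. We first find a choice with $D'(1)\ne0$.

Take any $F_0\in V$ and $G_0\in V^*$, and let $a=b(F_0,G_0)$. Since $b$ is non-degenerate and $a\ne0$, there are arbitrarily small vectors $u$ and $v$ with
$$
b(u,G_0)=b(F_0,v)=0,\qquad e:=b(u,v)\ne0.
$$
Put $F_1=F_0+u$, $F_2=F_0-u$, $G_1=G_0+v$ and $G_2=G_0-v$. Choose the remaining laminations so that $F_1,\dots,F_d$ and $G_1,\dots,G_d$ are bases. Then $M$ has rank $d$, and its left and right kernels are both spanned by $x=(-2,1,1,0,\dots,0)$. So the cofactor matrix of $M$ is $(c\,x_jx_k)$ for some $c\ne0$. With $\psi(s)=s\log s$, we obtain
$$
D'(1)=c\sum_{j,k}x_jx_k\,\psi(M_{jk})=2c\bigl(\psi(a+e)+\psi(a-e)-2\psi(a)\bigr).
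$$
This is non-zero because $\psi$ is strictly convex.

By continuity, there is $\eta>0$ such that $D'$ has no zero in $[1-\eta,1+\eta]$ for all choices near this one. For those choices, $\kappa=1$ is the only zero of $D$ in this interval.

Take sequences over the chosen $F_j$ and $G_k$. By $(*)$, we have $F'_{n,j}\in V$ and $G'_{n,k}\in V^*$ for large $n$. Hence the matrix
$$
\bigl(b(F_{n,j},G_{n,k})^{K_n}\bigr)=\bigl(b(F'_{n,j},G'_{n,k})\bigr)
$$
has rank at most $d$. Since $K_n\to1$, we conclude that $K_n=1$ for large $n$.
\end{proof}

\subsection{The correspondences are eventually trivial}
We call an open set $O\subset\ML(S)-\{0\}$ \emph{settled} if the following holds for every compact set $C\subset O$: for all large $n$, every $(F,F')\in R_n$ with $F\in C$ satisfies $F'=F$. Any union of settled open sets is settled.

\begin{lemma}[Linearity on boxes]\label{lem:linear}
Let $(V,V^*)$ be a box. There are linear maps $L_n\to\id$ of the vector space of the chart of $V$ with the following property. For every compact set $C\subset V$ and all large $n$, every $(F,F')\in R_n$ with $F\in C$ satisfies $F'=L_nF$. If $V^*$ meets a settled open set, then $V$ is settled.
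\end{lemma}

\begin{proof}
Let $b$ be the form of the box. Choose a basis $G_1,\dots,G_d$ in $V^*$, and sequences $(G_{n,k},G'_{n,k})$ over its members. By $(*)$, for large $n$ both $\{G_{n,k}\}_k$ and $\{G'_{n,k}\}_k$ are bases contained in $V^*$, and both converge to $\{G_k\}_k$. Since $b$ is non-degenerate, the equations
$$
b(L_nu,G'_{n,k})=b(u,G_{n,k})\quad(1\le k\le d)
$$
define linear maps $L_n$, and $L_n\to\id$.

By $(*)$ and the compactness of $C$, for large $n$ every $(F,F')\in R_n$ with $F\in C$ has $F'\in V$. By Lemma \ref{lem:K=1},
$$
b(F',G'_{n,k})=i(F',G'_{n,k})=i(F,G_{n,k})=b(F,G_{n,k}).
$$
Hence $F'=L_nF$. If $V^*$ meets a settled open set, we choose the $G_k$ in the intersection. Then $G'_{n,k}=G_{n,k}$, and so $L_n=\id$, for large $n$.
\end{proof}

\begin{proposition}\label{prop:settled}
For all large $n$, every $(F,F')\in R_n$ satisfies $F'=F$.
\end{proposition}

\begin{proof}
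Fix a box $(V,V^*)$, and let $L_n$ be as in Lemma \ref{lem:linear}. We first show that $V$ is settled. Let $(V_s,V_s^*)$, $b_s$ and $\mathsf{G}$ be given by Proposition \ref{prop:discrete} for $V$. For each $s$, choose bases $\{F_j\}\subset V_s$ and $\{G_k\}\subset V^*_s$, and sequences over their members. Both bases lie in $V$. So for large $n$ we have $F'_{n,j}=L_nF_{n,j}\in V_s$ and $G'_{n,k}=L_nG_{n,k}\in V^*_s$. Therefore
$$
b_s(L_nF_{n,j},L_nG_{n,k})=i(F'_{n,j},G'_{n,k})=i(F_{n,j},G_{n,k})=b_s(F_{n,j},G_{n,k}).
$$
Since $\{F_{n,j}\}_j$ and $\{G_{n,k}\}_k$ are bases, $L_n$ preserves $b_s$. There are finitely many $s$, so $L_n\in\mathsf{G}$ for large $n$. As $\mathsf{G}$ is discrete and $L_n\to\id$, we have $L_n=\id$ for large $n$. Thus $V$ is settled.

By Lemma \ref{lem:boxes} and Fubini's theorem, almost every lamination lies in the first cone of a box whose second cone meets $V$. By Lemma \ref{lem:linear}, the union $O$ of all settled open sets is therefore dense.

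For every $g\in\MCG^*(S)$, the pair $(gV,gV^*)$ is a box and $gV^*$ meets $O$. Hence $gV$ is settled. The action of $\MCG^*(S)$ on $\PML(S)$ is minimal, so the sets $gV$ cover $\ML(S)-\{0\}$. Thus $\ML(S)-\{0\}$ is settled. We apply this to a compact set that meets every ray. Since $R_n$ is invariant under scaling, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Suppose that the existence statement fails for every $\varepsilon>0$. Then there are counterexamples $R_n$ with $(1/n)$-dense domains. There are finitely many possible surfaces $S'$, so we may assume that $S'$ is independent of $n$. By Proposition \ref{prop:convergence}, Lemma \ref{lem:K=1} and Proposition \ref{prop:settled}, infinitely many of the $R_n$ are not counterexamples. This is a contradiction.

Suppose that uniqueness fails for every $\varepsilon>0$. Then there are non-trivial $u_n\in\MCG^*(S)$ that fix pointwise cones $A_n\subset\ML(S)$ with $(1/n)$-dense projections. For every curve $\alpha$, choose $\alpha_n\in A_n$ with $\alpha_n\to\alpha$. For any curve $\beta$,
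$$
i(u_n(\beta),\alpha_n)=i(\beta,\alpha_n)\to i(\beta,\alpha).
$$
By Lemma \ref{lem:convergence}, $u_n(\beta)\to\beta$. The curves with weight one form a discrete subset of $\ML(S)$, so $u_n(\beta)=\beta$ for large $n$.

A filling pair of curves has finite stabilizer, and $\MCG^*(S)$ acts faithfully on curves. Hence some finite set of curves has trivial pointwise stabilizer. It follows that $u_n$ is trivial for large $n$, a contradiction. \qed

\section{Rigidity of the marked length spectrum}\label{sec:A}

\subsection{Stretch factors and intersection numbers}
The idea of reading boundary invariants from lengths of products goes back to Otal \cite{Otal}. The case $g_1=g_2=\id$ of the next lemma is Proposition 2.3 of Choi and Kim \cite{CK}, and we follow their argument.

\begin{lemma}[Product formula]\label{lem:product}
Let $\varphi_1,\varphi_2,g_1,g_2$ be orientation preserving mapping classes of a connected surface, with $\varphi_1$ and $\varphi_2$ pseudo-Anosov. Suppose that
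$$
c_1=i(\varphi_1^-,g_2\varphi_2^+)>0,\qquad c_2=i(\varphi_2^-,g_1\varphi_1^+)>0.
$$
Then $f_n=g_1\varphi_1^ng_2\varphi_2^n$ is pseudo-Anosov for large $n$, and
$$
\frac{\lambda(f_n)}{\lambda(\varphi_1)^n\lambda(\varphi_2)^n}\to c_1c_2.
$$
\end{lemma}

\begin{proof}
The curve graph is Gromov hyperbolic, and the pseudo-Anosov classes are exactly its loxodromic mapping classes (\cite{MM}). We use the Farey graph in complexity one. The element $f_n$ preserves a concatenation of translates of segments of quasi-axes of $\varphi_1$ and $\varphi_2$, whose lengths tend to infinity. Since $c_1,c_2>0$, the two segments at each junction head towards distinct ideal points, so the Gromov products at the junctions are bounded. Hence the concatenation is a quasi-geodesic, and $f_n$ is pseudo-Anosov, for large $n$.

Put $\mu=\lambda(\varphi_1)\lambda(\varphi_2)$ and $H=g_1\varphi_1^+$. Applying \eqref{eq:northsouth} twice, we obtain
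\begin{equation}\label{eq:product}
\mu^{-n}f_n(F)\to c_1\,i(F,\varphi_2^-)\,H
\end{equation}
uniformly for $F$ near $H$. So any small closed neighborhood of $[H]$ is mapped into itself by $f_n$ for large $n$, and hence contains $[f_n^+]$. We can therefore choose multiples $F_n$ of $f_n^+$ with $F_n\to H$. Substituting them in \eqref{eq:product}, we get $\mu^{-n}\lambda(f_n)F_n\to c_1c_2H$.
\end{proof}

\subsection{Reduction to one subsurface}\label{subsec:reduction}
We begin the proof of Theorem \ref{thm:A}. By \S\ref{subsec:mapping}, we may replace an exceptional surface by its quotient sphere. We thus assume that neither $S$ nor $S'$ is exceptional, and we take $\varepsilon$ from Theorem \ref{thm:B}.

Let $\Gamma_0$ be the subgroup of those $\gamma\in\Gamma$ such that $\gamma$ and $\rho(\gamma)$ preserve the orientation, and $\rho(\gamma)$ acts trivially on $H_1(S';\mathbb{Z}/3\mathbb{Z})$. It is normal and of finite index in $\Gamma$. Let $\sigma$ be the multicurve of Ivanov's decomposition of $\rho(\Gamma_0)$. For each component $Y$ of $S'-\sigma$ of positive complexity, let $\rho_Y\colon\Gamma_0\to\MCG^*(Y)$ be the induced homomorphism.

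\begin{lemma}[One subsurface realizes all lengths]\label{lem:onepiece}
There is a component $Y$ such that $\ell(\rho_Y(\gamma))=K\ell(\gamma)$ for every pseudo-Anosov $\gamma\in\Gamma_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:spectrum} and \eqref{eq:max}, every pseudo-Anosov $\gamma\in\Gamma_0$ satisfies
\begin{equation}\label{eq:max2}
K\ell(\gamma)=\max_Y\ell(\rho_Y(\gamma)).
\end{equation}
We call such a $\gamma$ \emph{short on $Y$} if $\ell(\rho_Y(\gamma))<K\ell(\gamma)$. This property is invariant under conjugation in $\Gamma_0$.

Let $\gamma_1,\gamma_2\in\Gamma_0$ be pseudo-Anosov. As $\Gamma_0$ is non-elementary, we can replace $\gamma_2$ by a conjugate that is independent of $\gamma_1$. By Lemma \ref{lem:product}, $\gamma_1^n\gamma_2^n$ is pseudo-Anosov for large $n$, and
$$
\ell(\gamma_1^n\gamma_2^n)=n\ell(\gamma_1)+n\ell(\gamma_2)+O(1).
$$
On the other hand, the triangle inequality in $\teich(Y)$ gives
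$$
\ell(\rho_Y(\gamma_1^n\gamma_2^n))\le n\ell(\rho_Y(\gamma_1))+n\ell(\rho_Y(\gamma_2))+o(n).
$$
In view of \eqref{eq:max2}, for large $n$ the element $\gamma_1^n\gamma_2^n$ is short on every $Y$ on which $\gamma_1$ or $\gamma_2$ is short.

If every $Y$ had a short element, we would obtain by induction one element that is short on all of them. This contradicts \eqref{eq:max2}.
\end{proof}

\subsection{The correspondence on an orbit}
Fix $Y$ as in Lemma \ref{lem:onepiece}. The group $\rho_Y(\Gamma_0)$ is non-trivial, so it contains a pseudo-Anosov class of $Y$.

We use Theorem 5.1 of Clay and Uyanik \cite{CU}. It concerns a group that acts on finitely many Gromov hyperbolic spaces so that, in each action, some element is loxodromic and every other element is loxodromic or has a periodic orbit. It asserts that some element is loxodromic in all the actions. Applying it to the curve graphs of $S$ and $Y$, we obtain $\varphi\in\Gamma_0$ such that both $\varphi$ and $\rho_Y(\varphi)$ are pseudo-Anosov. We write
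$$
F=\varphi^+,\quad G=\varphi^-,\quad F'=\rho_Y(\varphi)^+,\quad G'=\rho_Y(\varphi)^-.
$$

\begin{lemma}[Intersection numbers along the orbit]\label{lem:orbit}
There is $c>0$ such that
\begin{equation}\label{eq:orbit}
i(F',\rho_Y(g)F')=c\,i(F,gF)^K\quad(g\in\Gamma_0).
\end{equation}
\end{lemma}

\begin{proof}
We first check that $g$ fixes $[F]$ if and only if $\rho_Y(g)$ fixes $[F']$. If $g$ fixes $[F]$, it commutes with a positive power of $\varphi$. Then $\rho_Y(g)$ commutes with a positive power of $\rho_Y(\varphi)$, and fixes $[F']$.

Conversely, suppose that $\rho_Y(g)$ fixes $[F']$. It commutes with $\rho_Y(\varphi)^m$ for some $m>0$. So the elements $g\varphi^{mn}g^{-1}\varphi^{-mn}$ lie in the kernel of $\rho_Y$. If $g$ did not fix $[F]$, it would not fix $[G]$ either, and these elements would be pseudo-Anosov for large $n$ by Lemma \ref{lem:product}. This contradicts Lemma \ref{lem:onepiece}.

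In particular, both sides of \eqref{eq:orbit} vanish when $g$ fixes $[F]$. Now fix an element $k\in\Gamma_0$ that does not fix $[F]$, and let $g\in\Gamma_0$ be any element that does not fix $[F]$. The four numbers
$$
i(F,gF),\quad i(G,kG),\quad i(F',\rho_Y(g)F'),\quad i(G',\rho_Y(k)G')
$$
are positive. Hence Lemma \ref{lem:product} applies to $f_n=g\varphi^nk\varphi^{-n}$ and to $\rho_Y(f_n)$. By Lemma \ref{lem:onepiece}, $\lambda(\rho_Y(\varphi))=\lambda(\varphi)^K$ and $\lambda(\rho_Y(f_n))=\lambda(f_n)^K$ for large $n$. In the limit, we obtain
$$
i(F',\rho_Y(g)F')\,i(G',\rho_Y(k)G')=i(F,gF)^K\,i(G,kG)^K.
$$
This is \eqref{eq:orbit} with $c=i(G,kG)^K/i(G',\rho_Y(k)G')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
If $Y$ is exceptional, we replace it by its quotient sphere before applying Lemma \ref{lem:orbit}. This changes neither its complexity nor the translation lengths. We also replace $F'$ by $c^{-1/2}F'$. By Lemma \ref{lem:orbit} and the invariance of the intersection number,
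$$
R=\{(gF,\rho_Y(g)F')\mid g\in\Gamma_0\}
$$
is a $K$-correspondence. Its domain is dense in $\Lambda(\Gamma_0)=\Lambda(\Gamma)$, and hence is $\varepsilon$-dense. By Theorem \ref{thm:B}, $K=1$, and there is a unique isotopy class of homeomorphisms $h\colon S\to Y$ with
\begin{equation}\label{eq:h}
h(gF)=\rho_Y(g)F'\quad(g\in\Gamma_0).
\end{equation}
In particular $\xi(Y)=\xi(S)\ge\xi(S')$. Therefore $\sigma$ is empty, $Y=S'$, and $\rho_Y$ is the restriction of $\rho$.

For $g_0\in\Gamma_0$, the homeomorphism $\rho(g_0)^{-1}hg_0$ also satisfies \eqref{eq:h}. By uniqueness,
\begin{equation}\label{eq:conjugate}
\rho(g_0)=hg_0h^{-1}\quad(g_0\in\Gamma_0).
\end{equation}

We claim that the centralizer of $\Gamma_0$ in $\MCG^*(S)$ is trivial. Let $u$ lie in it. Since $u$ commutes with $\varphi$, we have $uF=tF$ for some $t>0$. Hence $u(gF)=t\,gF$ for all $g\in\Gamma_0$. Since $u$ preserves the positive number $i(F,kF)$, we get $t=1$. So $hu$ satisfies \eqref{eq:h}, and $u$ is trivial.

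Let $\gamma\in\Gamma$. As $\Gamma_0$ is normal in $\Gamma$, \eqref{eq:conjugate} shows that $\gamma^{-1}h^{-1}\rho(\gamma)h$ centralizes $\Gamma_0$. Hence $\rho(\gamma)=h\gamma h^{-1}$, and $h$ induces the desired isometry $\Phi$. Two such isometries differ by an isometry of $\teich(S)$ that commutes with $\Gamma$. This isometry is an element of $\MCG^*(S)$, and it is trivial by the claim. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{coro:full}]
Apply Theorem \ref{thm:A} to the isomorphism if $\xi(S_2)\le\xi(S_1)$, and to its inverse otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:normal}]
An infinite normal subgroup $N$ contains a pseudo-Anosov element (\cite{Ivanov}), together with all its conjugates. So $N$ is non-elementary and $\Lambda(N)=\PML(S)$. The map in the statement is surjective by the existence part of Theorem \ref{thm:A}, and injective by the uniqueness part.
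\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:schottky}]
Choose pairwise independent pseudo-Anosov classes $\varphi_1,\dots,\varphi_m$, with $m\ge2$, whose fixed points form an $\varepsilon$-dense set. A subgroup containing a non-zero power of each of them is non-elementary, and its limit set contains these points. Sufficiently high powers of the $\varphi_j$ freely generate a convex cocompact group, by a theorem of Farb and Mosher \cite{FM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:tukia}]
Under these assumptions, Kim and Zimmer (\S1.2.2 of \cite{KZ}) prove that
$$
\sup_{\gamma\in\Gamma_1}\bigl|\delta_1d_T(x_1,\gamma x_1)-\delta_2d_T(x_2,\rho(\gamma)x_2)\bigr|<\infty
$$
for $x_j\in\teich(S_j)$. Applying this to the powers of $\gamma$, we obtain \eqref{eq:spectrum} with $K=\delta_1/\delta_2$. The assertion follows from Theorem \ref{thm:A}.
\end{proof}

\subsection{Remarks on the assumptions}\label{subsec:examples}
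\begin{enumerate}
\item
Theorem \ref{thm:A} fails for general non-elementary subgroups. Let $S$ be closed of genus at least three. Let $\alpha$ be a separating curve and $\beta$ a non-separating curve that together fill $S$, and put $N=i(\alpha,\beta)$. The twists $T_\alpha$ and $T_\beta$ freely generate a non-elementary group $\Gamma$. By Thurston's construction \cite{Thurston}, $e^{\ell(\gamma)}$ is the spectral radius of the image of $\gamma\in\Gamma$ under
$$
T_\alpha\mapsto\begin{pmatrix}1&N\\0&1\end{pmatrix},\qquad
T_\beta\mapsto\begin{pmatrix}1&0\\-N&1\end{pmatrix}.
$$
Conjugation by the rotation through $\pi/2$ interchanges these matrices. So the automorphism of $\Gamma$ that interchanges $T_\alpha$ and $T_\beta$ preserves $\ell$. It is not induced by a homeomorphism, because no homeomorphism takes $\alpha$ to $\beta$.
\item
Theorem \ref{thm:A} fails when $\xi(S')>\xi(S)$. If $S'\to S$ is a finite unbranched covering, the pull-back of complex structures is an isometric embedding $\teich(S)\to\teich(S')$. Suitable powers of the generators of a group as in Corollary \ref{coro:schottky} lift to $S'$. Choosing lifts gives a homomorphism that preserves $\ell$, defined on a free group with $\varepsilon$-dense limit set.
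\end{enumerate}

\section{Appendix}
We prove Lemma \ref{lem:twist}. Estimates of this type are well known for powers of Dehn twists (see \cite{FLP}, \cite{Ivanov} and \cite{Minsky2}). We need them for arbitrary twisting numbers.

All terms in \eqref{eq:twist1} and \eqref{eq:twist2} are continuous, and homogeneous of degree one in each of $F$ and $G$. So we may assume that $F$ and $G$ are integral multicurves with $m=m_\gamma(F)>0$ and $m'=m_\gamma(G)>0$. Write $t=t_\gamma(F)$ and $t'=t_\gamma(G)$. Then
$$
\Delta_\gamma(F,G)=mm'\left|\frac tm-\frac{t'}{m'}\right|.
$$
For an arc crossing the annulus $(\mathbb{R}/\mathbb{Z})\times[0,1]$, its \emph{winding} is the change of the first coordinate along a lift to $\mathbb{R}\times[0,1]$. Two such arcs with windings $s$ and $s'$ meet at least $|s-s'|-1$ times. If they are straight and distinct, they meet at most $|s-s'|+1$ times.

\begin{proof}[Proof of \eqref{eq:twist1}]
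Fix a hyperbolic metric in which the curves of $P$ are geodesics, and an embedded collar $A$ of $\gamma$. The implied constants below depend only on these choices and on the coordinates.

Put $F$ in the standard position that defines its Dehn--Thurston coordinates. Each of its $m$ crossings with $\gamma$ determines a lift of $F$ that joins the two ends of the annular cover associated with $\gamma$. This lift winds $t/m+O(1)$ times in the central annulus. On each side, it then follows one of finitely many model arcs through a pair of pants, and crosses a lift of a curve of $P$. It never crosses that lift again, because the standard position has no bigon with $P$. Hence the winding between its ideal endpoints, measured by orthogonal projection to $\gamma$, is $t/m+O(1)$.

The geodesic with these endpoints has the same total winding. The part of a geodesic crossing $\gamma$ that lies outside $A$ projects to a set of bounded length in $\gamma$. So each of the $m$ arcs in which the geodesic representative of $F$ crosses $A$, counted with multiplicity, has winding $t/m+O(1)$. The same holds for $G$. Geodesics realize the intersection number, and therefore
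$$
i(F,G)\ge mm'\left(\left|\frac tm-\frac{t'}{m'}\right|-O(1)\right).
$$
This is \eqref{eq:twist1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:twist2}]
Put $F^\gamma$, $G^\gamma$ and $\gamma$ pairwise in minimal position, without triple points. Choose a thin annulus $(\mathbb{R}/\mathbb{Z})\times[0,1]$ around $\gamma$ that meets $F^\gamma\cup G^\gamma$ in $m+m'$ disjoint vertical arcs.

We obtain a representative of $F$ by replacing the $m$ arcs of $F^\gamma$ with straight arcs that shift their endpoints by $t$ places. The winding of each new arc differs from $t/m$ by at most one. We do the same for $G$. Nothing changes outside the annulus, so
$$
i(F,G)\le i(F^\gamma,G^\gamma)+mm'\left(\left|\frac tm-\frac{t'}{m'}\right|+3\right).
$$
Starting from $F$ and $G$, and shifting by $-t$ and $-t'$, we get the same inequality with the two pairs interchanged. This proves \eqref{eq:twist2}.
\end{proof}

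\end{document}
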